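\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\lra}{\longrightarrow}

\title[The stable range for non-orientable surfaces]{The stable range for mapping class groups\\ of non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the slope of homological stability for mapping class groups of non-orientable surfaces, with coefficients in any field. Away from the prime $2$ the homology in genus $g$ is stable up to degree about $2g/3$, which is twice the best range previously known. At the prime $2$ the known slope $1/3$ cannot be improved. Both vanishing lines are attained infinitely often. In particular, the moduli space of real curves without real points has stable rational cohomology in the same range as the moduli space of complex curves.
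\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $S_{g,b}$ be the connected sum of $g$ projective planes with $b$ open discs removed, and let
$$\cN_{g,b} := \pi_0(\mathrm{Diff}_\partial(S_{g,b}))$$
be its mapping class group. Wahl \cite{Wahl} proved that these groups satisfy homological stability, in degrees up to about $g/4$. Randal-Williams \cite{RW} improved this to about $g/3$, and Randal-Williams and Wahl \cite{RWW} obtained the same slope with twisted coefficients. We know of no better range, even rationally.

For orientable surfaces of genus $h$, Harer's theorem \cite{Harer} holds in degrees up to about $2h/3$, by work of Boldsen \cite{Boldsen} and Randal-Williams \cite{RW} (see also \cite{HVW}). Relations found by Morita \cite{Morita} show that this slope is optimal. Adding a crosscap to such a surface gives a non-orientable surface of genus $2h+1$, so the slopes $2h/3$ and $g/3$ correspond, and one might expect $1/3$ to be the true slope for $\cN_{g,b}$. The purpose of this paper is to show that this is so at the prime $2$ and at no other prime.

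\subsection{The stable range}

Boundary connected sum with a M\"obius band defines a homomorphism $\cN_{g-1,b} \to \cN_{g,b}$, and we state our results in terms of its relative homology.

\begin{mthm}\label{thm:A}
Let $g \geq 2$ and $b \geq 1$.
\begin{enumerate}[(i)]
\item $H_d(\cN_{g,b}, \cN_{g-1,b}; \bZ[\tfrac12]) = 0$ for $3d < 2(g-1)$.
\item $H_d(\cN_{g,b}, \cN_{g-1,b}; \bZ) = 0$ for $3d < g-1$.
\end{enumerate}
\end{mthm}

\begin{mthm}\label{thm:B}
For every $l \geq 1$,
$$H_{4l}(\cN_{6l+1,1}, \cN_{6l,1}; \bQ) \neq 0 \quad\text{and}\quad H_{2l}(\cN_{6l+1,1}, \cN_{6l,1}; \bF_2) \neq 0.$$
\end{mthm}

These groups lie exactly on the two lines of Theorem \ref{thm:A}. By universal coefficients the first remains non-zero over every $\bF_p$. So for every field of coefficients, neither the slope nor the constant term in Theorem \ref{thm:A} can be improved.

Part (i) of Theorem \ref{thm:A} is our main result. Part (ii) is due to Randal-Williams. It is stated in \cite[\S 1.4]{RW} with the endpoint $3d = g-1$ included, but Theorem \ref{thm:B} shows that this endpoint must be dropped. (For $l=1$, compare the calculation of first homology in \cite{Korkmaz}.) We therefore include the short proof.

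\subsection{Stable homology}

By \cite{Wahl, GMTW} the stable homology of these groups is that of $\Omega^\infty_0 \mathbf{MTO}(2)$, and their stable rational cohomology is $\bQ[\zeta_1, \zeta_2, \ldots]$ with $\zeta_i$ of degree $4i$.

\begin{mcor}\label{cor:C}
For $g \geq 3$, $b \geq 0$ and $3d \leq 2g-4$,
$$H_d(\cN_{g,b}; \bZ[\tfrac12]) \cong H_d(\Omega^\infty_0 \mathbf{MTO}(2); \bZ[\tfrac12]).$$
\end{mcor}

The moduli space of real algebraic curves of genus $h$ without real points is rationally equivalent to $B\cN_{h+1,0}$. Its rational cohomology is therefore $\bQ[\zeta_1, \zeta_2, \ldots]$ in degrees $3d \leq 2h-2$, which is the range of \cite{Boldsen, RW} for complex curves of the same genus. We will also see that the monomials of degree $4l$ in the $\zeta_i$ are linearly independent in $H^*(\cN_{g,1};\bQ)$ if and only if $g \geq 6l+1$.

\subsection{Twisted coefficients}

Our induction requires a stronger statement. Let $\Bbbk$ be a field of characteristic different from $2$, and let $\Bbbk^w$ be the orientation local system of a surface $R$. Put
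$$\bH_+(R) := H_1(R;\Bbbk), \qquad \bH_-(R) := H_1(R;\Bbbk^w).$$
A \emph{coefficient system of degree $j$} will mean a tensor product $V$ of $j$ functors, each of which is $\bH_+$ or $\bH_-$.

\begin{mthm}\label{thm:D}
If $V$ has degree $j$ and $g \geq 2$, then $H_d(\cN_{g,1}, \cN_{g-1,1}; V) = 0$ for $3d + j < 2(g-1)$.
\end{mthm}

Unlike \cite{RW}, we do not treat surfaces with further tangential structure.

\subsection{Remarks on the proof}

We use Wahl's complex of one-sided arcs, whose connectivity grows like $g$. Its simplices are classified by chord diagrams. Cutting along $k$ arcs which create $f$ new boundary components lowers the genus by $k+f$, so the diagrams with large $f$ are the obstacle to a good range. In \cite{RW} they are removed by passing to a subcomplex, which is only about $g/3$-connected. By Theorem \ref{thm:B}, no argument which works integrally can do better.

We keep these diagrams and cancel them against each other. Each new boundary component can be joined to a neighbour by one short arc, and this organises the diagrams into cubes. The homology of a cube consists of classes in which every new boundary component takes part, and such classes have high degree. The cancellation is by units except at certain blocks of chords, and at the smallest block it is by a factor of $2$. Nine diagrams survive. We dispose of them by hand, mostly by reflecting the base point of the arcs.

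The relative form of the spectral sequence argument, and Lemma \ref{lem:Transposition}, come from \cite{RW}. The link between boundary components and twisted coefficients goes back to Ivanov \cite{Iv93}, and the cancellation is in the spirit of Forman's discrete Morse theory \cite{Forman}. Inverting $2$ has improved other stable ranges, for example in \cite{Sierra}. The unstable classes of Theorem \ref{thm:B} are adapted from those of Morita and Kawazumi--Morita \cite{Morita, KM}; see \cite{GKRW} for their role in the orientable case.

\subsection{Outline}

In Section \ref{sec:Coeff} we study the effect of boundary components on relative homology. In Section \ref{sec:Res} we set up the resolution and its decomposition into cubes, and in Section \ref{sec:Cubes} we estimate the homology of a cube. Section \ref{sec:Proof} completes the proofs of Theorems \ref{thm:A} and \ref{thm:D}, and Section \ref{sec:Unstable} proves Theorem \ref{thm:B}. The combinatorics of chord diagrams is in Appendix \ref{app:Diagrams}.

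\section{Coefficient systems and boundary components}\label{sec:Coeff}

\subsection{Conventions}

Unless we say otherwise, a \emph{surface} $R$ is compact, connected and non-orientable, and has a chosen \emph{outer} boundary component, along which we form boundary connected sums. The other boundary components are \emph{inner}. We write $\bar R$ for the result of capping them with discs, and $\Gamma(R)$ for the mapping class group.

A \emph{pair of genus $g$} is a pair $(R,R')$ in which $R = R' \natural S_{1,1}$ has genus $g$. We write $H_q(R,R';V)$ for the homology of the mapping cone of
$$C_*(\Gamma(R');V(R')) \lra C_*(\Gamma(R);V(R)).$$
If $g=1$ then $R'$ is orientable, and \emph{we replace the source by zero}. These groups are finite-dimensional \cite{Iv87}. Elements of $\Gamma(R')$ (of $\Gamma(R)$ if $g=1$) act trivially on them. If $x$ is a class supported on a subsurface, with coefficients coming from that subsurface, and $\varphi$ is a mapping class supported in its complement, then there is a product class $\varphi \times x$ of one degree higher.

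For $V$ of degree $j$, the \emph{excess} of $H_q(R,R';V)$ is
$$e := 3q + j - 2(g-1).$$
Let $(P_g)$ be the statement that $H_q(S_{g,1}, S_{g-1,1};V)$ vanishes whenever its excess is negative. This is vacuous for $g=1$, and is Theorem \ref{thm:D} for $g \geq 2$.

\subsection{Inner boundaries}

Write $\bar V$ for the coefficients $R \mapsto V(\bar R)$. If $B$ is the set of inner boundaries of $R$, their homology classes give an exact sequence
\begin{equation}\label{eq:Holes}
0 \lra \Bbbk^B \lra \bH_\pm(R) \lra \bH_\pm(\bar R) \lra 0
\end{equation}
in which $\Bbbk^B$ is a trivial module. For $J \subset B$ let
$$K_J \subset H_q(R,R';\bar V)$$
be the intersection of the kernels of the maps which cap the individual members of $J$. Thus $K_\emptyset$ is the whole group.

A \emph{core} of $(R,R')$ is a pair $(R_0,R_0')$ without inner boundaries, together with a decomposition $(R,R') = (R_0 \natural \Pi, R_0' \natural \Pi)$ in which $\Pi$ is planar. The surface $\Pi$ determines relative orientations of the inner boundaries. Every choice of these arises from some core, since a boundary can be slid around a one-sided loop. For $F_1, F_2 \in B$ put $\ell := T_{12}T_1^{-1}T_2^{-1} \in \Gamma(\Pi)$, where the three Dehn twists are about curves enclosing $F_1 \cup F_2$, $F_1$ and $F_2$.

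\begin{lem}\label{lem:Holes}
Suppose that $(P_g)$ holds, and let $(R,R')$ have genus $g$.
\begin{enumerate}[(i)]
\item $K_J=0$ if $e < \tfrac32 |J|$. In particular, if $e \leq 1$ then any core induces an isomorphism onto $H_q(R,R';\bar V)$.
\item Let $J = \{F_1,F_2\}$ and $e=3$, and choose one core for each of the two relative orientations of $F_1$ and $F_2$. Then $K_J$ is spanned by the classes $\ell \times x$, with $x$ a class on one of these cores.
\end{enumerate}
\end{lem}

\begin{proof}
Capping $F \in B$ has a section, given by boundary connected sum with an annulus. The resulting idempotents $\pi_F$ commute up to conjugation, and $K_J$ is the image of $\prod_{F \in J}(1-\pi_F)$.

We use induction on $|B|$, the case $B = \emptyset$ being $(P_g)$. Choose $F \in B$, lying in $J$ if possible, and let $(Q,Q')$ be the result of capping it. By \cite{Gramain} there is an extension
$$1 \lra \pi_1(\Fr(Q)) \lra \Gamma(R) \lra \Gamma(Q) \lra 1,$$
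where the frame bundle $\Fr(Q)$ is a circle bundle over the orientation cover of $Q$. Hence $H_2(\Fr(Q)) = \bH_+(Q) \oplus \bH_-(Q)$, and $H_1(\Fr(Q))$ is an extension of this module by $\Bbbk$. Apply the relative Hochschild--Serre spectral sequence and \eqref{eq:Holes}. We find that the kernel of capping $F$ has a filtration whose quotients are subquotients of the following groups:
\begin{enumerate}[(a)]
\item $H_{q-1}(Q,Q';\bar V \otimes \bar\bH_\pm)$, of excess $e-2$;
\item $H_{q-1}(Q,Q';\bar V)$, of excess $e-3$, once for the circle fibre and twice for each $F' \in B \setminus \{F\}$;
\item groups coming in the same way from $H_2(\Fr(Q))$, of excess at most $e-5$.
\end{enumerate}
The idempotent $\pi_{F'}$ acts on all of this. It is zero on the terms belonging to $F'$, and on the others it acts as it does for $(Q,Q')$. So if $F \in J$ then $K_J$ is built from groups $K_{J \setminus \{F\}}$ of excess at most $e-2$ and groups $K_{J \setminus \{F,F'\}}$ of excess at most $e-3$. This proves (i) for $J \neq \emptyset$. For $J = \emptyset$ the only further term is $H_q(Q,Q';\bar V)$.

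In (ii) take $F = F_2$. Only the two terms in (b) belonging to $F_1$ survive. They have excess $0$, so come from any core, and they correspond to pushing $F_2$ around $F_1$ on the two sheets of the orientation cover. They are thus represented by the classes $\ell \times x$, which lie in $K_J$.
\end{proof}

\subsection{Two crosscaps}

\begin{lem}\label{lem:Twist}
Suppose that $(P_g)$ holds, and let $x \in H_q(R_0,R_0';V)$ have excess $0$, where $R_0 = S_{g,1}$. Then for every $\varphi \in \Gamma(S_{2,1})$,
$$\varphi \times x = 0 \in H_{q+1}(R_0 \natural S_{2,1}, R_0' \natural S_{2,1};V).$$
\end{lem}

\begin{proof}
The group $\Gamma(S_{2,1})$ is $\langle t,y \mid yty^{-1} = t^{-1}\rangle$, and $y^2$ is the boundary twist $T$ \cite[Appendix]{Stukow}. So $T$ spans $H_1(\Gamma(S_{2,1});\Bbbk)$, and we may take $\varphi = T$.

Push $S_{2,1}$ into the interior, and let $(Q,Q')$ be its complement, which has one inner boundary. In excess $0$ capping is injective on $H_q(Q,Q';V)$, by \eqref{eq:Holes} and Lemma \ref{lem:Holes}. Sliding the inner boundary around a one-sided loop in $Q'$ (in $Q$ if $g=1$) gives a diffeomorphism which therefore fixes $x$. It conjugates $T$ to $T^{-1}$. It also extends over $S_{2,1}$, and so acts trivially on the group in the statement. Hence $T \times x = -T \times x$.
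\end{proof}

The following is a special case of \cite[Lemma 8.2]{RW}, and holds also with coefficients in $\bZ$. Let $P_1$ and $P_2$ be M\"obius bands.

\begin{lem}\label{lem:Transposition}
There is a $u \in \Gamma(P_1 \natural P_2)$ such that the map
$$H_d(R_0 \natural P_2, R_0;V) \lra H_d(R_0 \natural P_1 \natural P_2, R_0 \natural P_1;V)$$
sends $x$ to the image of the absolute class $\pm u \times \partial x$, where $\partial x \in H_{d-1}(\Gamma(R_0);V)$. If $R_0$ has genus $0$ the map is zero.
\end{lem}

\begin{proof}
Let $u$ be a transposition of the two crosscaps which carries $R_0 \natural P_2$ to $R_0 \natural P_1$. Conjugation by $u$ gives a chain homotopy from the inclusion of $\Gamma(R_0 \natural P_2)$ to a map into $\Gamma(R_0 \natural P_1)$. On $\Gamma(R_0)$ this homotopy is $u \times -$.
\end{proof}

The complements of any two such crosscaps are related by a mapping class, so they have the same image in absolute homology. To show that $x$ maps to zero it is thus enough to show that $u \times \partial x$ comes from the complement of some crosscap.

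\section{Resolutions}\label{sec:Res}

\subsection{Arcs and diagrams}

Fix a point $*$ on the boundary of a surface $R$. Let $\cG(R)$ be the simplicial complex whose simplices are isotopy classes of systems of one-sided loops based at $*$, disjoint away from $*$, whose complement is connected and non-orientable. We call these loops \emph{arcs}.

\begin{thm}[{Wahl \cite[Theorem 3.3]{Wahl}}]\label{thm:Wahl}
If $R$ has genus $g$ then $\cG(R)$ is $(g-3)$-connected.
\end{thm}

Reading off the ends of the arcs of a simplex $\sigma$ from left to right gives a \emph{diagram}: a word in which each of $k$ letters, or \emph{chords}, occurs twice, taken up to renaming. It has \emph{gaps} $0, \ldots, 2k$, where gap $i$ follows the $i$th letter. Each chord, in positions $i$ and $i'$, imposes the relations
$$\text{gap } (i-1) \sim \text{gap } (i'-1), \qquad \text{gap } i \sim \text{gap } i'.$$
We call the equivalence classes \emph{faces}. As the arcs are one-sided, the faces are the boundary components of the cut surface $R_\sigma$ which come from the component containing $*$. In going round a face one traverses its gaps alternately rightwards and leftwards. Gaps $0$ and $2k$ lie in the \emph{base face}, and the other faces are \emph{holes}.

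The \emph{cost} of a diagram with $k$ chords and $f$ holes is $c := k+f$. Comparing Euler characteristics shows that $R_\sigma$ has genus $g-c$. The number $k-f$ is the genus of a neighbourhood of the arcs, so it is at least $1$. By the classification of surfaces, a diagram occurs in $\cG(R)$ if and only if $c<g$. The group $\Gamma(R)$ is then transitive on the simplices with that diagram, with stabiliser $\Gamma(R_\sigma)$.

For a pair $(R,R')$ of genus $g \geq 2$ with $* \in R'$, let $X$ be the mapping cone of
$$C_*(\Gamma(R'); C_*(\cG(R')) \otimes V(R')) \lra C_*(\Gamma(R); C_*(\cG(R)) \otimes V(R)).$$
By Theorem \ref{thm:Wahl},
\begin{equation}\label{eq:Onto}
H_d(X) \lra H_d(R,R';V) \quad\text{is surjective for } d \leq g-2.
\end{equation}
Order the chords of a diagram by their first occurrences, which fixes the signs in the differential. Then $X$ is the total complex of complexes $X_D$, one for each diagram of cost less than $g$, placed in simplicial degree $k-1$. By Shapiro's lemma $H_q(X_D)$ is the homology of the pair $(R_\sigma,R'_\sigma)$, of genus $g-c$, with coefficients restricted from $(R,R')$. For $c = g-1$ this agrees with our convention on pairs of genus $1$.

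\begin{proof}[Proof of Theorem \ref{thm:A} (ii)]
Use integer coefficients, put $*$ on the outer boundary, and induct on $g$, for all $b$ at once. We may suppose $d \geq 1$ and $3d<g-1$. If $k \geq 2$ then $c \leq 2k-1 \leq 3(k-1)$, so $H_{d-k+1}(X_D)=0$. By \eqref{eq:Onto} the map of Lemma \ref{lem:Transposition} is therefore surjective. But $3(d-1)<g-3$, so $\partial x$ comes from genus $g-3$, and $u \times \partial x$ comes from the complement of a crosscap.
\end{proof}

\subsection{Cubes}

Deleting a chord changes the number of holes by at most $1$. We call the chord \emph{splitting} if this number increases. Deleting a splitting chord preserves the cost, and deleting any other chord lowers it. We obtain a filtration of $X$ by subcomplexes $X^{\leq c}$. In the quotient $X^c := X^{\leq c}/X^{\leq c-1}$ the simplicial differential deletes only splitting chords.

The \emph{leading letter} of a hole is the letter just before its first gap. To \emph{expand} a diagram at a hole, replace its leading letter $x$ by $yxy$, where $y$ is a new chord. This merges the hole with the face to the left of $x$, called its \emph{parent}, and so preserves the cost. The other holes keep their leading letters. Thus for any set $I$ of holes of $D$ there is a diagram $D_I$, with new chords $y_i$ for $i \in I$. Call $D$ \emph{reduced} if it is not an expansion of another diagram.

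A \emph{block} of $D$ is a subword of the form
$$x_1\, x_2x_1\, x_3x_2 \cdots x_nx_{n-1}\, x_n$$
whose first letter is the leading letter of a hole. A block contains exactly one hole, which is not the parent of any other, and deleting the block does not affect the other holes. The words with $n=1,3,4$ have no hole. So a block is either \emph{short}, of the form $abab$, or \emph{long}, with $n \geq 5$. Expanding it gives the word of the same form with $n+1$ chords.

\begin{prop}\label{prop:Cubes}
Every diagram is $D_I$ for a unique reduced $D$ and a unique $I$. The complex $X^c$ has a finite filtration whose quotients are direct sums of complexes $T_D$, one for each reduced $D$ of cost $c$. Here $T_D$ is the total complex of the $X_{D_I}$, and its simplicial differential deletes only the following chords:
\begin{enumerate}[(i)]
\item the chords $y_i$ for $i \in I$;
\item the last chord of the expanded block, if $i \in I$ is the hole of a block.
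\end{enumerate}
\end{prop}

Both deletions give the diagram $D_{I \setminus \{i\}}$, so $T_D$ is a cube with one direction for each hole. We prove Proposition \ref{prop:Cubes} in Appendix \ref{app:Diagrams}.

\section{The homology of the cubes}\label{sec:Cubes}

In this section and the next, fix $g \geq 2$ and suppose that $(P_h)$ holds for all $h<g$. Fix $V$ of degree $j$, and $d$ with $3d+j<2(g-1)$; note that $d \leq g-2$. Let $(R,R') = (S_{g,2},S_{g-1,2})$, and \emph{put $*$ on the inner boundary}. Every face is then an inner boundary of $R_\sigma$.

\subsection{Filtering the coefficients}

A simplex $\sigma$ determines a filtration
$$L_0 \subset L_1 \subset L_2 \subset L_3 = \bH_\pm(R).$$
Here $L_2 = \bH_\pm(R_\sigma)$, the subspace $L_1$ is spanned by the classes of the faces, and $L_0$ is spanned by the classes $h_i$ of the holes of short blocks. The quotient $L_2/L_1$ is $\bH_\pm(\bar R_\sigma)$, and the other quotients are trivial $\Gamma(R_\sigma)$-modules. In particular $L_3/L_2 = \Bbbk^k$, the coordinates being the intersection numbers with the arcs. For $\bH_+$ we co-orient each arc rightwards at its ends, and for $\bH_-$ we orient it from its first end to its second.

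This gives a filtration $V^{\leq p}$ of $V$, compatible with stabilisation. The associated graded $\gr V$ is a sum of copies of systems $\bar V'$. If $t$ of the tensor factors lie in trivial quotients then $V'$ has degree $j-t$, and we say that the summand has $t$ \emph{trivial factors}. For a diagram with $k$ chords and $f$ holes, the relevant group is $H_{d-k+1}(X_D;\bar V')$. Its excess is
\begin{equation}\label{eq:Excess}
3(d-k+1) + (j-t) - 2(g-k-f-1) \;\leq\; 2 - (k-2f) - t.
\end{equation}
So by Lemma \ref{lem:Holes} its subgroup $K_J$ vanishes unless
\begin{equation}\label{eq:Crit}
k - 2f + t + \tfrac32|J| \leq 2.
\end{equation}

\subsection{The surviving diagrams}

In the following list the diagrams in item $(c)$ have cost $c$.

\begin{prop}\label{prop:List}
Let $D$ be reduced, and $q := d-k+1$. Then $H_d(T_D)=0$ unless $D$ is listed below. In those cases, the graded quotients of $H_d(T_D)$ for the filtration induced from $V$ are spanned by the indicated parts of $H_q(X_D;\gr V)$.
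\begin{enumerate}[(1)]
\item $aa$: the summands with $t \leq 1$.
\item $aabb$ and $abba$: the summand with $t=0$.
\item $abab$, with hole $F$: the subgroup $K_{\{F\}}$ of the summand with $t=0$, and the summands with $t \leq 2$ in which some trivial factor is $h$.
\item A short block together with one further chord: the summands with $t=1$ and trivial factor $h$.
\item $abcabc$, with holes $F_1$ and $F_2$: the subgroup $K_{\{F_1,F_2\}}$ of the summand with $t=0$.
\item Two short blocks: the summands with $t=2$ and trivial factors $h_1$ and $h_2$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1}. First filter $T_D$ so as to separate the source and target of each direction belonging to a long block. We then regard that block, expanded or not, as a fixed part of the diagram.

Given a simplex of type $D_I$, let $\sigma$ be obtained from it by deleting those $y_i$ which do not belong to blocks. Filter $V$ using $\sigma$, with $L_0$ spanned by the holes of the unexpanded short blocks of $D$. The remaining differentials preserve this filtration, since they either leave $\sigma$ unchanged or delete a splitting chord from an expanded short block. They induce isomorphisms on $L_2/L_1$ and $L_1/L_0$, the inclusion on $L_0$, and a coordinate projection on $L_3/L_2$.

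The associated graded complex is thus a direct sum. A summand is specified by placing each tensor factor in $L_2/L_1$, in the span of some $h_i$, in the arc coordinates of some short block, or in the remaining trivial part.

\vspace{1ex}
\noindent\textbf{Step 2}. Fix such a summand and a direction $i$. Call the direction \emph{split} if on homology its differential becomes an isomorphism after capping the hole $i$. There are four cases.

(a) \emph{The hole is not in a block.} Capping the hole gives back the surface cut along $y_i$, up to a collar. So the direction is split.

(b) \emph{The block is short, and no factor is placed in it.} The expanded block is $yaybab$, and the differential deletes $y$ and $b$, with the same sign. After capping the hole, each of these two maps is induced by a diffeomorphism onto the same pair of surfaces. The two diffeomorphisms agree on the boundary up to isotopy, so they induce the same isomorphism on homology. As $2$ is invertible, the direction is split.

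(c) \emph{The block is short, and some factor is $h_i$.} Then the source is zero.

(d) \emph{The block is short, $s \geq 1$ factors lie in its arc coordinates, and none is $h_i$.} These factors have a basis of words of length $s$ in $y,a,b$ in the source, and in two letters $1,2$ in the target. Deleting $y$ acts by $(y,a,b) \mapsto (0,1,2)$, and deleting $b$ acts by $(y,a,b) \mapsto (1,2,0)$. Consider the words in $a,b$ which contain $b$, together with $y^s$. Each survives exactly one of the two deletions, and their images run once through the basis of the target. These words and the target therefore span a subcomplex in which the direction is split. The quotient is concentrated in the source.

\vspace{1ex}
\noindent\textbf{Step 3}. We have reduced to cubes in which a set $J$ of directions is split, and each other direction is concentrated in its source or in its target. Consider the resulting cube of homology groups.

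Let $i \in J$ be the hole which begins furthest to the right. It is not the parent of any other hole of $J$, so capping it commutes with the differentials in the other directions. The differential in direction $i$ is injective, with cokernel the kernel of this capping map. Repeat the argument for these kernels, working from right to left. We find that the cube has homology only at the vertex where no hole of $J$ is expanded, and that there it is $K_J$. Hence \eqref{eq:Crit} must hold for the diagram at that vertex.

\vspace{1ex}
\noindent\textbf{Step 4}. Let $D_0$ be the result of deleting the blocks of $D$, with $k_0$ chords and $f_0$ holes. All of these holes lie in $J$, so $D_0$ contributes $(k_0-f_0) + f_0/2$ to the left side of \eqref{eq:Crit}. Here $k_0-f_0 \geq 1$ unless $D_0$ is empty.

A long block or an expanded short block contributes at least $3$ to $k-2f$. An unexpanded short block contributes $0$ to $k-2f$. To the other terms it contributes $3/2$ in case (b), at least $1$ in case (c), and at least $5/2$ in case (d).

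Suppose there are no blocks. Then $(k,f)$ is $(1,0)$, $(2,0)$, $(2,1)$ or $(3,2)$. The only diagram with $(k,f) = (2,1)$ is $abab$, which is a block. In a diagram with $(k,f) = (3,2)$, deleting any chord leaves a hole, so the chords cross in pairs and the diagram is $abcabc$. This gives (1), (2) and (5). One short block gives (3) and (4), and two give (6).

Finally, the left side of \eqref{eq:Crit} is always positive, so the same estimate shows that none of our pieces has homology in degree $d-1$. The graded quotients of $H_d(T_D)$ are therefore quotients of the groups listed.
\end{proof}

Since $c \leq 2k-1$, none of the listed diagrams has a splitting chord. So each $X_D$ in the list is a subcomplex of $X^c$.

\section{Proof of Theorem \ref{thm:D}}\label{sec:Proof}

Capping the inner boundary of $R$ has a section, so by \eqref{eq:Onto} the map
$$\rho : H_d(X) \lra H_d(R,R';V) \lra H_d(\bar R,\bar R';V)$$
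is surjective. We must show that it is zero. By Proposition \ref{prop:List}, $H_d(X^c)=0$ for $c>6$.

\subsection{The mirror}

Slide the inner boundary of $R'$ around a one-sided loop. This gives a diffeomorphism $\mu$ which reflects that boundary, fixes $*$, and becomes isotopic to the identity after capping. It acts on $X$ by reversing diagrams, so it preserves the filtration by cost, and $\rho \circ \mu = \rho$.

Taking the generalised $1$-eigenspace of $\mu$ is an exact functor. So if $\mu-1$ is invertible on $H_d(X^c)$, then $H_d(X^{\leq c})$ and $H_d(X^{\leq c-1})$ have the same image under $\rho$. We show next that this holds for all $c \geq 3$.

If a diagram $D$ is its own reverse, then $\mu$ acts on $X_D$ as $\pm\mu_D$. The sign is that of the permutation of the chords. The diffeomorphism $\mu_D$ of $R_\sigma$ reflects the base face, and acts on the holes as reversal does. It acts trivially on homology once all the faces are capped.

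\subsection{Costs $3$, $4$ and $6$}

Here $k-2f \geq 0$, so by \eqref{eq:Excess} we have $H_{q-1}(X_D;\gr V)=0$. Hence every class in $H_q(X_D;\gr^p V)$ lifts to $H_q(X_D;V^{\leq p})$.

Let $T$ be the Dehn twist about the hole of a short block. It acts on $\bH_\pm(R)$ by $v \mapsto v + \phi(v)h$, where $\phi$ is the intersection number with the hole. This is a non-zero combination of the two arc coordinates of the block. So $N := T-1$ lowers the filtration of $V$ by $3$. On $\gr V$ it acts by replacing one trivial factor $v$ by $\phi(v)h$, summed over the factors.

But $T$ is central in $\Gamma(R_\sigma)$, so $N$ induces zero on $H_q(X_D;V)$. By lifting, it follows that classes in the image of $N$ on $H_q(X_D;\gr V)$ contribute nothing to the graded quotients of $H_d(T_D)$. This applies to every summand in which one trivial factor is $h$ and the other trivial factor, if there is one, is killed by $\phi$. Therefore
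$$H_d(X^4) = H_d(X^6) = 0.$$

For $D = abab$ two kinds of class remain. Reversal exchanges the two chords, so $\mu = -\mu_D$. It carries gap $1$, traversed rightwards, to gap $3$, traversed leftwards. So $\mu_D$ preserves the orientation of the hole $F$, and hence fixes $h$, $T$ and $\phi$.

The first kind has two trivial factors, $h$ and an arc coordinate taken modulo $\ker\phi$. These classes have excess $0$, so they are detected after capping all faces, and $\mu_D$ fixes them.

The second kind is $K_{\{F\}}$, in excess at most $2$. By Lemma \ref{lem:Holes}, capping the base face is injective on this group. After that capping $\mu_D$ is isotopic to an element of the mapping class group, so it fixes these classes too.

Thus $\mu$ acts by $-1$ on the graded quotients of $H_d(X^3)$.

\subsection{Cost $5$}

The faces of $abcabc$ are the base face $\{0,3,6\}$, and the holes $F_1 = \{1,4\}$ and $F_2 = \{2,5\}$. The group $H_d(X^5)$ is a quotient of $K_{\{F_1,F_2\}}$, in excess at most $3$. By Lemma \ref{lem:Holes} it is spanned by classes $\ell \times x$ for two cores.

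Orient $F_1$ and $F_2$ so that gaps $1$ and $2$ are traversed rightwards. Reversal exchanges these oriented holes. It also exchanges the chords $a$ and $c$, so $\mu = -\mu_D$.

Suppose first that the two orientations are induced by one orientation of the planar surface $\Pi$. By Lemma \ref{lem:Holes}, capping the base face is injective on $K_{\{F_1,F_2\}}$. After that capping, $\mu_D$ differs by a mapping class from a half twist in $\Pi$ exchanging the two holes, and this half twist fixes $\ell \times x$. So $\mu$ acts on these classes by $-1$.

For the other relative orientation, choose $\Pi$ with an orientation which traverses gaps $0$, $2$ and $6$ rightwards, and gaps $1$ and $5$ leftwards. An arc in $\Pi$ joining two gaps traversed in opposite directions is one-sided in $R$. So there are such arcs $y$ joining the gaps $(0,1)$, $(5,6)$ and $(1,2)$, and they can be chosen to miss the curves of $T_2$, $T_1$ and $T_{12}$ respectively.

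In each of the three resulting diagrams $y$ crosses only one other chord. Deleting any other chord cannot then give $abcabc$, so $y$ is the only splitting chord. Hence $T_2 \times x$, $T_1 \times x$ and $T_{12} \times x$ are boundaries in $X^5$, and so is $\ell \times x$.

Thus $\mu$ acts by $-1$ on $H_d(X^5)$.

\subsection{Cost $2$}

The group $H_d(X^2)$ is spanned by classes $\sigma \otimes x$, where $\sigma = \{a,b\}$ has one of the two diagrams and $x$ is a class of excess $0$ on a core of $R_\sigma$. Let $Q$ be a neighbourhood of $\sigma$ and the inner boundary. It has genus $2$, and each of $a$ and $b$ has non-orientable complement in it. So there is a $\varphi \in \Gamma(Q)$ with $\varphi(a) = b$.

For a suitable sign, $\sigma \otimes x \pm a \otimes (\varphi \times x)$ is a cycle in $X^{\leq 2}$. Its image under $\rho$ is $\pm\varphi \times x$, which is zero by Lemma \ref{lem:Twist}. Hence the image of $\rho$ is that of $H_d(X^{\leq 1})$.

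\subsection{Cost $1$}

On $X^{\leq 1}$ the map $\rho$ factors through the homology with coefficients in $V(\bar R)$, which we filter by the images of the $L_i$. For $\bH_-$ the class of the base face equals that of the inner boundary, so it dies in $\bar R$. For $\bH_+$ it is negated by $\mu_D$. In both cases $\mu_D$ negates the arc coordinate, as it reverses the orientation and the co-orientation of the arc. So $\mu$ acts by $-1$ on the summands with $t=1$.

The summands with $t \geq 2$ vanish by \eqref{eq:Excess}, and the summand with $t=0$ comes from a core. Hence the map of Lemma \ref{lem:Transposition}, with $R_0 = S_{g-2,1}$, is surjective. If $g=2$ it is zero.

If $g \geq 3$, the image of $\partial x$ in $H_{d-1}(R_0,R_0';V)$ has excess
$$3(d-1) + j - 2(g-3) \leq 0.$$
By $(P_{g-2})$ and Lemma \ref{lem:Twist}, the class $u \times \partial x$ comes from the complement of a crosscap. So the map is again zero. This proves $(P_g)$, and hence Theorem \ref{thm:D}. \qed

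\begin{proof}[Proof of Theorem \ref{thm:A} (i) and Corollary \ref{cor:C}]
Lemma \ref{lem:Holes} with $J = \emptyset$ extends Theorem \ref{thm:D} with constant coefficients to all $b \geq 1$. This holds for every field of characteristic different from $2$. The integral homology groups are finitely generated, so Theorem \ref{thm:A} (i) follows.

For $b \geq 1$ the map from $H_d(\cN_{g,b};\bZ[\frac12])$ to the stable homology is thus surjective for $3d \leq 2g-1$ and bijective for $3d \leq 2g-4$. The stable homology does not depend on $b$ \cite{Wahl}. So capping a boundary component which is not the last is bijective for $3d \leq 2g-4$, and it is split surjective in all degrees. The resolution by discs in \cite[\S 11]{RW} deduces from exactly these two properties that capping the last boundary component is bijective in the same range. That argument applies with any constant coefficients.
\end{proof}

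\section{Unstable classes}\label{sec:Unstable}

We now prove Theorem \ref{thm:B}. Put $g = 6l+1$.

\subsection{Rational coefficients}

Passing to the orientation cover of the closed surface gives a homomorphism from $\cN_{6l,1}$ to the mapping class group of an orientable surface of genus $6l-1$. Rationally, it pulls back the Miller--Morita--Mumford class $\kappa_{2i}$ to $2\zeta_i$, and the odd classes to zero \cite{ERW}.

Morita \cite{Morita} proved that in genus $h$ every $\kappa_n$ is a polynomial in $\kappa_1, \ldots, \kappa_{\lfloor h/3\rfloor}$. Hence in $H^{4l}(\cN_{6l,1};\bQ)$ the class $\zeta_l$ is a polynomial in $\zeta_1, \ldots, \zeta_{l-1}$. By Theorem \ref{thm:A} (i), the stable cohomology injects into $H^{4l}(\cN_{6l+1,1};\bQ)$. So restriction to $\cN_{6l,1}$ is not injective, which proves the first claim.

\subsection{The prime $2$}

Let $\pi : E \to B\cN_{g,1}$ be the universal bundle of closed surfaces, and put $\cH := H_1(S_{g,0};\bQ^w)$, which has dimension $6l$. Since $H^0(S_{g,0};\bQ^w)=0$, there is a unique class $\nu \in H^1(E;\bQ^w \otimes \cH)$ restricting to the identity of $\cH$ on the fibre. Define
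$$\tau := \pi_!(\nu^3) \in H^1(\cN_{g,1};\Lambda^3\cH), \qquad \delta := \tau^{2l} \in H^{2l}(\cN_{g,1};\Lambda^{6l}\cH).$$
We show that $\delta$ is non-zero, and that it restricts to zero on $\cN_{g-1,1}$.

Both arguments use the following observation. Let $Q \subset S_{g,0}$ be the complement of a M\"obius band, and restrict to mapping classes supported in $Q$. A M\"obius band has no cohomology with coefficients in $\bQ^w$. So $\cH = H_1(Q,\partial Q;\bQ^w)$, and $\nu$ is the tautological class relative to the boundary of the $Q$-bundle.

\vspace{1ex}
First let $Q$ be orientable, of genus $3l$. Then $\tau$ restricts to Morita's extension of the Johnson homomorphism. Restrict further to the product of the mapping class groups of $l$ disjoint subsurfaces of genus $3$ with one boundary component. There $\tau = \tau_1 + \cdots + \tau_l$. The $\tau_i$ commute and $\tau_i^3=0$, so $\delta$ is a non-zero multiple of $\tau_1^2 \cdots \tau_l^2$.

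In genus $3$ the volume form is, up to a scalar, a signed sum over the $15$ ways of contracting six vectors in pairs. By the contraction formula of Kawazumi--Morita \cite{KM} (see also \cite[\S 3]{KRW}), each full contraction of two copies of $\tau_i$ equals $\pm\kappa_1$. Since $15$ is odd, $\tau_i^2$ is a non-zero multiple of $\kappa_1$. This class is non-zero in genus $3$ \cite{Boldsen, RW}, so $\delta \neq 0$.

\vspace{1ex}
Now let $Q = S_{g-1,1}$. Then $\cH' := H_1(Q;\bQ^w)$ has codimension $1$ in $\cH$, with quotient $H_0(\partial Q;\bQ)$. As an absolute class on the $Q$-bundle, $\nu$ comes from the tautological class $\nu'$ with coefficients in $\cH'$. So $\tau$ is the image of $\pi_!(\nu\cdot\nu'^2)$, which has coefficients in $\cH \otimes \Lambda^2\cH'$.

The projection of this class to $(\cH/\cH') \otimes \Lambda^2\cH'$ is, up to sign, the integral of $\nu'^2$ over the boundary circle. That circle is null-homologous in $\cH'$, so along it $\nu'$ is pulled back from the base, and the integral vanishes. Hence $\tau$ comes from $\Lambda^3\cH'$, and $\delta$ comes from $\Lambda^{6l}\cH' = 0$.

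\vspace{1ex}
The group $\cN_{g,1}$ acts on $\Lambda^{6l}\cH$ by a character $\chi$ with values $\pm 1$. We have shown that the finitely generated group $H_{2l}(\cN_{g,1},\cN_{g-1,1};\bZ^\chi)$ has positive rank. Since $\bZ^\chi/2 = \bF_2$, the second claim of Theorem \ref{thm:B} follows. \qed

\appendix

\section{On chord diagrams}\label{app:Diagrams}

Here we prove Proposition \ref{prop:Cubes}. We write $E-z$ for the result of deleting a chord $z$ from a diagram $E$.

Inserting a chord whose ends lie in different faces merges those two faces and does not affect the others. A chord $z$ is splitting precisely when $E$ arises from $E-z$ in this way. We then call whichever of the two faces begins later the \emph{new hole} of $E-z$. Note also that a leading letter is always the first occurrence of its chord, because the gaps following the two occurrences lie in the same face.

\subsection{Reduced diagrams}

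Call a chord $y$ of $E$ \emph{removable} if it occurs in a subword $yxy$, its \emph{triple}, and this $x$ is the leading letter of a hole of $E-y$. Equivalently, $E$ is an expansion of $E-y$ with new chord $y$. The four gaps around the letters of the triple then lie in one face.

\begin{lem}\label{lem:Local}
Let $z$ be a splitting chord of $E$, and let $yxy$ be a subword with $z \neq x,y$, lying to the left of the leading letter of the new hole $G$. Then $y$ is removable in $E$ if and only if it is removable in $E-z$.
\end{lem}

\begin{proof}
No gap next to $y$ lies in $G$. So $G$ is also a hole of $E-y-z$, and it begins after the gap following $x$. Inserting $z$ merges $G$ with another face, which does not affect whether $x$ is a leading letter.
\end{proof}

The triples of distinct removable chords $y$ and $y'$ are disjoint. Otherwise there would be a subword $yy'yy'$, and its gaps do not lie in one face. If $y$ lies to the left of $y'$, then by Lemma \ref{lem:Local} it is removable in $E-y'$. So $E$ is obtained from $E-y-y'$ by expanding at two of its holes, and each of $y$ and $y'$ stays removable when the other is deleted.

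It follows that $E = D_I$ for a unique reduced $D$ and a unique $I$, and that the removable chords of $E$ are exactly the $y_i$. This is the first claim of Proposition \ref{prop:Cubes}.

\subsection{Signatures}

A \emph{site} of $E = D_I$ is either the leading letter of a hole or the triple of a removable chord. Sites are disjoint, and they correspond to the holes of $D$. The \emph{position} of a site is that of the corresponding leading letter in $D$.

The \emph{run} at a site is the longest subword of $D$ which begins at that leading letter and has the form
$$x_1\, x_2x_1\, x_3x_2 \cdots x_nx_{n-1}, \qquad n \geq 1.$$
It is \emph{closed} if the next letter is $x_n$, so that we have a block, and \emph{open} otherwise.

Each gap following a letter of the run, other than the first, lies in the same face as an earlier gap. So no other leading letter lies in the run. Nor can a subword of this form which begins at a leading letter contain a letter of a removable chord. Indeed, only $x_1$ and $x_n$ could occur in a triple. The former has different faces on its two sides, and the latter would enclose a second occurrence. Hence the run, and whether it is closed, can be read off in $E$ after undoing only the expansion at the site in question.

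Say that one run is \emph{lower} than another if it is closed and the other is open, or both are open and it is longer, or both are closed and it is shorter. The \emph{signature} of $E$ is the sequence
$$(\text{position}_1, \text{run}_1, \text{position}_2, \text{run}_2, \ldots)$$
taken over the sites from left to right. We order signatures lexicographically, counting a sequence as higher than any proper extension of it. The signature depends only on $D$. So the following lemma shows that filtering $X^c$ by signature proves the rest of Proposition \ref{prop:Cubes}.

\begin{lem}
Let $z$ be a splitting chord of $E$ which is not removable and is not the last chord of an expanded block. Then $E-z$ has strictly lower signature than $E$.
\end{lem}

\begin{proof}
The chord $z$ does not give a leading letter of $E$, since its two sides lie in one face. Nor is it the middle letter of the triple of a removable chord $y$. If it were, it would separate two different faces of $E-y$, and $E-y-z$ would have as many holes as $E$. But $E-z$ is $E-y-z$ with a subword $yy$ inserted, so $z$ would not be splitting.

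Let $p$ be the leading letter of the new hole of $E-z$. It is a site of $E-z$, but not a leading letter of $E$. If it lies in the triple of a removable chord of $E$ then it is the first letter of that triple, because the gaps following the other two letters are equivalent to earlier gaps.

Every site of $E$ lying entirely to the left of $p$ is a site of $E-z$. This is clear for leading letters, and for triples it is Lemma \ref{lem:Local}. The position of such a site does not increase, and its run does not become higher. For if $z$ is not a chord of the run then the run persists, and may be extended. If $z = x_s$ then the run is replaced by a closed one with $s-1$ chords.

Now consider the first site of $E-z$ which is not one of these. It begins at or before $p$. Either $E$ has no further site, or the next site of $E$ has strictly greater position, or that site is a triple $yx_1y$ beginning with $p$. In the first two cases we are done.

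In the last case the position does not increase, and the new run begins at $y$. Suppose first that $z$ is not among the chords $x_1, \ldots, x_n$ of the old run. Then the new run has at least $n+1$ chords. The old run was open, since otherwise the expanded block would persist in $E-z$ and contain no hole. So the new run is lower.

Suppose instead that $z = x_s$. Then the new run is closed, with the $s$ chords $y, x_1, \ldots, x_{s-1}$. It is lower unless the old run was closed and $s=n$, which is the case we have excluded.
\end{proof}

\end{document}
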